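\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{assumption}{Assumption}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Nonparametric Identification of Markups, Markdowns, and Biased Technical Change without Instruments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Market power and factor-biased technology are both measured from production data, but each is normally measured by assuming the other away or by bringing in instruments. We show that they are jointly and nonparametrically identified from a firm's own quantities and cash flows. The firm may have power in every market, and technology, demand, and supply shocks may be persistent and correlated. We require that the shocks be invertible from the firm's choices and that their innovations be additive and independent of the past. In a market with quantity data, the markup or markdown is point identified if and only if the market is not exactly log-linear. Augmenting productivities and elasticities of substitution then follow. For this class of shock processes, the results resolve the Diamond--McFadden--Rodriguez problem and separate monopsony from labor-augmenting productivity.
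\end{abstract}

\section{Introduction}

Production data are a principal source of evidence on market power and on the direction of technical change. Cost shares are turned into price markups (Hall, 1988; De Loecker and Warzynski, 2012) and wage markdowns (Dobbelaere and Mairesse, 2013; Yeh, Macaluso, and Hershbein, 2022). The same shares are turned into measures of labor-augmenting productivity (Doraszelski and Jaumandreu, 2018; Raval, 2019). The two readings give rival explanations of a low labor share, with very different implications for policy.

Each reading is usually obtained by ruling out the other. Diamond, McFadden, and Rodriguez (1978) showed that, even under perfect competition, the elasticity of substitution cannot be separated from the bias of technical change without restricting how technology evolves. Rubens, Wu, and Xu (2026) show that existing production approaches cannot separate markdowns from factor-augmenting productivity. The review by Fernald, Gandhi, Ruzic, and Traina (2026) places the tension between market power and technology at the center of its research agenda. The available remedies rely on parametric technologies, competitive input markets, or excluded variables that shift prices.

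To our knowledge, it has remained open whether markups, markdowns, and biased technology can be identified together, nonparametrically, from firms' accounts alone. This paper shows that they can, and gives a necessary and sufficient condition.

We study a firm that trades any number of outputs and inputs along unknown demand and supply curves. Each good has its own augmenting shock and, if its quantity is observed, its own demand or supply shock. The technology is an unknown set. The vector of shocks equals an unknown function of the past plus an independent innovation of unknown distribution. The components of the innovation may be dependent, and every lagged variable may predict every shock. The model therefore contains no excluded instrument and no covariance restriction.

Our starting point is an idea of Kasahara and Sugita (2020). They observe that the law of motion of productivity makes the control function the unknown link of a transformation model. The control function can thus be identified from dynamics before anything is known about technology, and a first-order condition then recovers the rest. We proceed in three steps. The first applies their idea to the whole vector of shocks and identifies it up to an invertible affine map, a conclusion that Duffy and Mavroeidis (2026) obtain for nonlinear vector autoregressions. With one shock, this ambiguity is a choice of units. With several, it mixes technology with demand and supply, and so contains the simultaneity problem itself. The second step, our main contribution, removes the ambiguity. By the envelope theorem, the derivative of observed profit with respect to a market's shocks depends only on that market's data, and this property ties the shocks to their markets. The third step recovers the technology from a growth-accounting identity.

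We obtain the identified set exactly. The markup or markdown in a market is point identified except in two cases: the quantity is unobserved, or the market is log-linear in a sense that can be checked in the population. In those cases it is identified up to one constant factor, and every positive factor fits the data. With a constant elasticity of substitution (CES) technology and isoelastic curves, log-linearity is a single equality among parameters, which cannot hold when the elasticity of substitution is below one. The results cover product-level markups under joint production. They also give markdowns and labor-augmenting productivity when only the revenue from output is observed.

Section \ref{sec:conf} reviews the confounding. Subsection \ref{sub:setting} states the model, and subsection \ref{sub:example} works through the CES case. Subsection \ref{sub:np} proves the main result, and subsection \ref{sub:capital} links different levels of capital. Subsection \ref{sub:alt} treats other configurations of shocks, the setting of Diamond, McFadden, and Rodriguez, and unknown conduct. Section \ref{sec:concl} concludes.

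\section{Confounding of Market Power and Biased Technology}\label{sec:conf}

Consider a firm with output $Y=e^{\omega^H}F(K,e^{\omega^L}L,M)$ and wage bill $W$, which buys materials $M$ at price one. Let $l=\ln L$ and $m=\ln M$. Let the markdown $\mu_L$ be the ratio of the marginal revenue product of labor to the wage. If $F$ is CES with elasticity of substitution $1/(1-\rho)$, cost minimization gives, for suitable units of $\omega^L$,
\begin{equation}\label{eq:share}
\ln(W/M)=\rho\,(l-m+\omega^L)-\ln\mu_L .
\end{equation}
This one equation has three unknowns, $\rho$, $\omega^L$, and $\mu_L$. The literature has met the resulting problem in three forms.

First, suppose that $\mu_L=1$. Every $\rho\neq0$ then satisfies (\ref{eq:share}) for some path of $\omega^L$. Diamond, McFadden, and Rodriguez (1978) prove the nonparametric version of this statement. Applied work responds with parametric trends (Le\'on-Ledesma, McAdam, and Willman, 2010) or with wage variation that is unrelated to technology or its innovations (Doraszelski and Jaumandreu, 2018; Raval, 2019).

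Second, suppose that $\rho$ is known. Then (\ref{eq:share}) reveals only $\rho\omega^L-\ln\mu_L$. Markdown studies hold $\omega^L$ fixed, while studies of non-neutral productivity hold $\mu_L$ fixed (Demirer, 2020; Raval, 2023). Rubens, Wu, and Xu (2026) allow both to vary by estimating a labor supply model together with a parametric production function.

Third, the same problem arises between two outputs. Their relative markup depends on the marginal rate of transformation, and hence on joint production and on unobserved product-specific productivity. Cairncross, Morrow, Orr, and Rachapalli (2023) show that a firm-level average markup can be identified without knowing these, whereas product-level markups are sensitive to them.

The model below treats outputs and inputs symmetrically, so that one argument addresses all three forms.

\section{Identification}

\subsection{Setting}\label{sub:setting}

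A firm trades in markets $j=1,\dots,n$. We omit firm and time subscripts where possible. Let $q_j$ be the log quantity and $v_j$ the cash flow, which is revenue for an output and minus expenditure for an input. In markets $j\le n_0$, both are observed and
\[
v_j=V_j(q_j,\zeta_j),
\]
where $\zeta_j$ is an unobserved demand or supply shock. In markets $j>n_0$, only $v_j$ is observed and $v_j=V_j(q_j)$.\footnote{A quality shock is allowed in such a market. As in Kasahara and Sugita (2020), it is absorbed into the unobserved quantity and into productivity.} Either group may be empty. Define
\[
\tau_j:=\frac{\partial V_j}{\partial q_j},\qquad \psi_j:=\frac{\partial V_j}{\partial \zeta_j},\qquad \mu_j:=\frac{\tau_j}{v_j},
\]
evaluated at the firm's choice. Terms involving $\zeta_j$ are absent for $j>n_0$. We call $\mu_j$ the wedge. The markup on an output is $1/\mu_j$, and the markdown on an input is $\mu_j$. Price taking corresponds to $\mu_j=1$.

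Each good has an augmenting shock $\omega_j$, and $u:=q+\omega$ is the vector of effective log quantities. Let $c$ be observed spending on any further inputs that all firms buy at common prices, with $c\equiv0$ if there are none. The technology is an arbitrary set $\mathcal F\subset\R^{n+1}$ of feasible pairs $(u,c)$. Given the state $s:=(\omega_1,\dots,\omega_n,\zeta_1,\dots,\zeta_{n_0})\in\R^N$, where $N=n+n_0$, the firm solves
\begin{equation}\label{eq:max}
\pi(s):=\max_{(u,c)\in\mathcal F}\ \sum_{j=1}^nV_j(u_j-\omega_j,\zeta_j)-c .
\end{equation}
Profit $\pi=\sum_jv_j-c$ is observed. The data from market $j$ are $b_j:=(q_j,v_j)$ for $j\le n_0$ and $b_j:=v_j$ for $j>n_0$. We collect them in $w:=(b_1,\dots,b_n)\in\R^N$.

\begin{assumption}\label{a:reg}
(a) For $j\le n_0$, $V_j$ is $C^2$ on $\R^2$ with $\partial V_j/\partial\zeta_j\ne0$ everywhere. For $j>n_0$, $V_j$ is $C^2$ on $\R$ with $V_j'\neq0$ everywhere. (b) At the firm's choices, $v_j$ and $\tau_j$ are positive for outputs and negative for inputs. (c) $\pi$ is bounded below, and no $u_j$ is a constant function of $s$.
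\end{assumption}

By part (a), $\zeta_j$, $q_j$, $\tau_j$, and $\psi_j$ are functions of $b_j$ alone, although these functions are unknown. The lower bound in (c) holds whenever variable profit is nonnegative.

\begin{assumption}\label{a:inv}
The firm's choices define a $C^2$ diffeomorphism $w=\Psi(s)$ from $\R^N$ onto an open set $\mathcal W\subset\R^N$, and $c$ is a $C^2$ function of $s$.
\end{assumption}

The inverse $\Psi^{-1}$ is a vector-valued version of the control function of Olley and Pakes (1996). When choices are smooth, it exists under a curvature condition on the technology. Suppose that $\mathcal F$ is the graph of a function $c=C(u)$, so that $\nabla C(u)=\tau$ at the optimum. The vector $w$ determines $q$, $\zeta$, and $\tau$. If $\nabla C$ has a smooth inverse, it also determines $u$ and $\omega=u-q$. If instead $c\equiv0$ and $u$ lies on a hypersurface, the same reasoning applies when the normal direction determines $u$ smoothly. A Cobb--Douglas technology violates these conditions, because its augmenting shocks are not distinct from one another. Subsection \ref{sub:alt} allows such redundancies.

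Let $x_t$ be a vector of observed predetermined variables whose support $\mathcal X$ is a smooth manifold.

\begin{assumption}\label{a:dyn}
The state satisfies $s_t=h(x_t)+\eta_t$, with $\eta_t$ independent of $x_t$. (a) The function $h:\mathcal X\to\R^N$ is $C^2$ and has rank $N$ at some point. (b) The innovation $\eta_t$ has a positive $C^2$ density $g$ with finite Fisher information. (c) No derivative of $\ln g$ in a nonzero direction is constant on a nonempty open set.
\end{assumption}

The leading case is the Markov process $s_t=H(s_{t-1})+\eta_t$, with $x_t=w_{t-1}$ and $h=H\circ\Psi^{-1}$. Part (a) then asks that the Jacobian of $H$ be nonsingular at one point. Further lags and past R\&D spending may also enter $x_t$. Part (c) holds for every positive real-analytic density, since otherwise $g$ would be exponential along a family of parallel lines and could not be integrable. Nondegenerate normal, Student, and finite normal mixture distributions satisfy (b) and (c).

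All functions may depend on an observed vector $k_t$ that contains the date, capital, and common input prices. We impose the assumptions, and conduct the analysis, at one fixed value of $k_t$. No independent variation in capital is used. Even if capital is a deterministic function of $(s_{t-1},k_{t-1})$, fixing it lets $s_{t-1}$ vary locally with $k_{t-1}$ offsetting the change, and (a) requires only local variation.

A structure consists of $(V_1,\dots,V_n,\mathcal F,h,g)$ and a rule for optimal choices, satisfying Assumptions \ref{a:reg}--\ref{a:dyn}. Two structures are observationally equivalent if they give the same set $\mathcal W$, the same $c$ as a function of $w$, and the same distribution of $w_t$ given $x_t$. Tildes will mark a second structure that is observationally equivalent to the true one.

\subsection{Identification in a Parametric Example}\label{sub:example}

A CES example shows where the information comes from. Let output, revenue, and the wage bill be
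\[
Y=e^{\omega^H}X^{\nu/\rho},\qquad X=\kappa+\Lambda^\rho+M^\rho,\qquad R=e^{\zeta_1}Y^\gamma,\qquad W=e^{\zeta_2}L^\delta ,
\]
where $\Lambda:=e^{\omega^L}L$ and $\kappa\ge0$ represents fixed capital. Assume that $\rho<1$, $\rho\ne0$, $0<\gamma\le1\le\delta$, and $0<\theta:=\gamma\nu<1$. The markup is $1/\gamma$ and the markdown is $\delta$. In the general notation, $q=(y,l)$ with $y=\ln Y$, $v=(R,-W)$, $\omega=(-\omega^H,\omega^L)$, and $c=M$.

With $a_1:=\zeta_1+\gamma\omega^H$ and $a_2:=\zeta_2-\delta\omega^L$, profit equals $e^{a_1}X^{\theta/\rho}-e^{a_2}\Lambda^\delta-M$. This function has a negative definite Hessian in $(\Lambda,M)$ and a positive interior maximum, so choices are smooth in $(a_1,a_2)$. The first-order conditions are
\begin{equation}\label{eq:cesfoc}
M=\theta R\,M^\rho/X,\qquad \delta W=\theta R\,\Lambda^\rho/X .
\end{equation}
They imply $\theta R-\delta W=M+\kappa M^{1-\rho}$, whose right side is strictly increasing in $M$. Hence $(R,W)$ smoothly determines $M$, then $X$ and $\Lambda$, and then $(a_1,a_2)$. Adding $(y,l)$ determines all four shocks, which verifies Assumption \ref{a:inv}.

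\paragraph{Step 1: The State.}
Proposition \ref{p:state} below recovers a vector $\hat s$ that is an unknown invertible affine transformation of $s$. We therefore know which functions of the data are affine in the shocks.

\paragraph{Step 2: Markup and Markdown.}
The shocks $\zeta_1=\ln R-\gamma y$ and $\zeta_2=\ln W-\delta l$ are affine in $\hat s$. Taking Hessians with respect to $\hat s$ eliminates them:
\[
\nabla^2\ln R=\gamma\,\nabla^2y,\qquad \nabla^2\ln W=\delta\,\nabla^2l .
\]
Thus $\gamma$ is identified unless $y$ is affine in the state, and $\delta$ is identified unless $l$ is. Curvature in the choice rule does the work of an instrument.

To see when there is curvature, let $\lambda:=\ln\theta+a_1+(\theta/\rho-1)\ln X$. From (\ref{eq:cesfoc}),
\[
y=\omega^H+\frac\nu\rho\ln X,\qquad m=\frac{\lambda}{1-\rho},\qquad l+\omega^L=\frac{\lambda-a_2-\ln\delta}{\delta-\rho}.
\]
If $\ln X$ were affine, then $\kappa/X$, $\Lambda^\rho/X$, and $M^\rho/X$ would be nonnegative multiples of exponentials of affine functions. They sum to one, so by convexity each would be constant. Then $W/R$ would be constant, and $(R,W)$ could not smoothly determine $(a_1,a_2)$. Therefore $y$ is never affine, and $l$ is affine if and only if $\rho=\theta$. Suppose that $\rho\neq\theta$.

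\paragraph{Step 3: Technology.}
Differentiating the production function and using the first-order conditions gives
\[
\gamma R\,\nabla y-\delta W\,\nabla l-\nabla M=\gamma R\,\nabla\omega^H+\delta W\,\nabla\omega^L .
\]
The left side is known, and $\nabla\omega^H$ and $\nabla\omega^L$ are constant vectors. Two states with different values of $W/R$ determine both. Equation (\ref{eq:share}) then yields $\rho$.

The second step used the isoelastic form of the curves. We now dispense with that form and with the CES technology.

\subsection{Nonparametric Identification}\label{sub:np}

\subsubsection{Step 1: Identification of the State}

Assumption \ref{a:dyn} gives the transformation model $\Psi^{-1}(w_t)=h(x_t)+\eta_t$. Kasahara and Sugita (2020) treat the scalar case by the method of Chiappori, Komunjer, and Kristensen (2015). The multivariate conclusion below is that of Duffy and Mavroeidis (2026), and we do not claim it as new. We give a short proof under our assumptions. Its last part follows the second-derivative arguments of Matzkin (2008) and Berry and Haile (2018).

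\begin{prop}\label{p:state}
Under Assumptions \ref{a:inv} and \ref{a:dyn}, the map $\phi:=\tilde\Psi^{-1}\circ\Psi$ is affine and invertible.
\end{prop}

\begin{proof}
By Assumption \ref{a:dyn}(a), there are an open ball $B\subset\R^N$ and a $C^2$ map $\iota:B\to\mathcal X$ with $h(\iota(\bar s))=\bar s$. Put $\chi:=\tilde h\circ\iota$. Equality of the conditional distributions and continuity give
\begin{equation}\label{eq:dens}
g(s-\bar s)=\tilde g(\phi(s)-\chi(\bar s))\,|\det D\phi(s)|\qquad\text{for all }s\in\R^N,\ \bar s\in B .
\end{equation}
Let $\ell:=\ln g$ and $\tilde\ell:=\ln\tilde g$. Differentiating the logarithm of (\ref{eq:dens}) in $\bar s$ removes the Jacobian:
\begin{equation}\label{eq:score}
\nabla\ell(s-\bar s)=D\chi(\bar s)'\,\nabla\tilde\ell(\phi(s)-\chi(\bar s)).
\end{equation}
If $s-\bar s$ has density $g$, then $\phi(s)-\chi(\bar s)$ has density $\tilde g$. Taking second moments in (\ref{eq:score}) gives $\mathcal I=D\chi'\,\tilde{\mathcal I}\,D\chi$ on $B$. Here $\mathcal I$ and $\tilde{\mathcal I}$ are the Fisher information matrices, which are positive definite by Assumption \ref{a:dyn}(c). In particular, $D\chi$ is invertible.

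Let subscripts on $\chi$ denote partial derivatives. Since each $\chi_j'\tilde{\mathcal I}\chi_r$ is constant, the array $\chi_{ij}'\tilde{\mathcal I}\chi_r$ is antisymmetric in $(j,r)$. It is also symmetric in $(i,j)$, and an array with both properties vanishes. Hence $\chi_{ij}=0$, and $D\chi$ is a constant invertible matrix $A$.

Differentiating (\ref{eq:score}) in $\bar s$ and in $s$ now gives, respectively,
\[
\nabla^2\ell(s-\bar s)=A'\,\nabla^2\tilde\ell\ A,\qquad \nabla^2\ell(s-\bar s)=A'\,\nabla^2\tilde\ell\ D\phi(s),
\]
with $\nabla^2\tilde\ell$ evaluated at $\phi(s)-\chi(\bar s)$. So $\nabla^2\ell(s-\bar s)\,[I-A^{-1}D\phi(s)]=0$ for all $\bar s\in B$. Fix $s$. The derivative of $\ell$ along any column of $I-A^{-1}D\phi(s)$ is constant on the ball $s-B$. By Assumption \ref{a:dyn}(c), every column is zero, so $D\phi(s)=A$.
\end{proof}

From here on, we regard the variables of both structures as functions of $s$, and $d$ denotes the differential in $s$. By Proposition \ref{p:state}, $\tilde\omega$ and $\tilde\zeta$ are affine functions.

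\subsubsection{Step 2: Identification of Markups and Markdowns}

Three identities hold in each structure. The definition of $V_j$ gives
\begin{equation}\label{eq:dv}
dv_j=\tau_j\,dq_j+\psi_j\,d\zeta_j .
\end{equation}
A firm in state $s$ could imitate the choice $(u(s'),c(s'))$ of any other state $s'$. Its profit from doing so is maximal at $s'=s$, so
\begin{equation}\label{eq:dc}
dc=\sum_j\tau_j\,du_j .
\end{equation}
Summing (\ref{eq:dv}) over $j$ and subtracting (\ref{eq:dc}) gives the envelope formula
\begin{equation}\label{eq:env}
d\pi=\sum_j(\psi_j\,d\zeta_j-\tau_j\,d\omega_j).
\end{equation}

Let $e_j$ and $f_j$ be the coordinate directions of $\omega_j$ and $\zeta_j$ in $\R^N$. Let $E_j$ be their span, with $E_j$ spanned by $e_j$ alone for $j>n_0$. Define $\tilde e_j$, $\tilde f_j$, and $\tilde E_j$ in the same way from the affine coordinates $(\tilde\omega,\tilde\zeta)$. For $e\in\R^N$, write $\pi_e$ for the derivative of $\pi$ in direction $e$. By (\ref{eq:env}), $\pi_{e_j}=-\tau_j$ and $\pi_{f_j}=\psi_j$. Using $w$ as coordinates, define the subspaces
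\[
G_0:=\{e:\pi_e\equiv0\},\qquad G_j:=\{e:\partial\pi_e/\partial b_i\equiv0\text{ for all }i\ne j\}.
\]
They involve only observed variables and the affine structure of the state. They are therefore the same in both structures.

\begin{lem}\label{l:split}
Under Assumptions \ref{a:reg}--\ref{a:dyn}: (a) if $\pi_e$ is constant, then $e\in G_0$; (b) $G_0=\bigoplus_j(G_0\cap E_j)$ and $G_j=E_j+G_0$. Part (b) also holds with $\tilde E_j$ in place of $E_j$.
\end{lem}

\begin{proof}
If $\pi_e$ were a nonzero constant, $\pi$ would be unbounded below along a line. This proves (a).

Write $e=\sum_ie^{(i)}$ with $e^{(i)}\in E_i$. By (\ref{eq:env}), $\pi_{e^{(i)}}$ is a function of $b_i$ alone, so $\partial\pi_e/\partial b_i=\partial\pi_{e^{(i)}}/\partial b_i$. If this derivative vanishes on the connected set $\mathcal W$, then $\pi_{e^{(i)}}$ is constant, and $e^{(i)}\in G_0$ by (a). This applies to every $i$ when $e\in G_0$, and to every $i\ne j$ when $e\in G_j$. The reverse inclusions are immediate. The same argument applies to the second structure.
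\end{proof}

We call a market $j\le n_0$ \emph{log-linear} if both of the following hold:
\begin{enumerate}
\item[(L1)] The log quantity $q_j$ is an affine function of $s$.
\item[(L2)] $V_j(q,\zeta)=\bar V_j(q+\epsilon\zeta)$ for some function $\bar V_j$ and some $\epsilon\neq0$.
\end{enumerate}
Let $\mathcal J$ be the set of markets that are log-linear or have no quantity data. In the example, both markets satisfy (L2), and $\mathcal J$ is empty unless $\rho=\theta$.

\begin{prop}\label{p:wedge}
Under Assumptions \ref{a:reg}--\ref{a:dyn}, there are constants $\alpha_j>0$ such that $\tilde\tau_j=\alpha_j\tau_j$ for all $j$. Moreover, $\alpha_j=1$ for $j\notin\mathcal J$.
\end{prop}

\begin{proof}
Fix $j$. Any constant of proportionality is positive by Assumption \ref{a:reg}(b). For $j\le n_0$, the forms $dq_j$ and $dv_j$ are linearly independent at every point. By (\ref{eq:dv}), so are $dq_j$ and $d\zeta_j$. Comparing (\ref{eq:dv}) across the structures gives
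\begin{equation}\label{eq:diff}
(\tau_j-\tilde\tau_j)\,dq_j=\tilde\psi_j\,d\tilde\zeta_j-\psi_j\,d\zeta_j\qquad(j\le n_0).
\end{equation}

\emph{Case 1: $j>n_0$.} By Lemma \ref{l:split}, $\tilde e_j\in E_j+G_0$. So $\tilde\tau_j=-\pi_{\tilde e_j}$ is a constant multiple of $\tau_j$.

\emph{Case 2: $j\le n_0$ and $G_0\cap E_j\ne\{0\}$.} Some nontrivial linear combination of $\tau_j$ and $\psi_j$ vanishes identically. Neither function is ever zero, so $\psi_j=\epsilon\tau_j$ for a constant $\epsilon\ne0$. Then $\pi_e$ is a constant multiple of $\tau_j$ for every $e\in G_j$. In particular, $\tilde\tau_j=\alpha_j\tau_j$ and $\tilde\psi_j=\beta\tau_j$ for constants $\alpha_j$ and $\beta$. Equation (\ref{eq:diff}) becomes
\[
(1-\alpha_j)\,dq_j=\beta\,d\tilde\zeta_j-\epsilon\,d\zeta_j .
\]
If $\alpha_j\ne1$, then $dq_j$ is constant, which is (L1). The affine map $s\mapsto(q_j,\zeta_j)$ is then onto $\R^2$. So $\partial V_j/\partial\zeta=\epsilon\,\partial V_j/\partial q$ on all of $\R^2$, which is (L2).

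\emph{Case 3: $j\le n_0$ and $G_0\cap E_j=\{0\}$.} We show that $\tilde\tau_j=\tau_j$. By Lemma \ref{l:split}, $\dim G_j=\dim G_0+2$, so $G_0\cap\tilde E_j=\{0\}$ as well. Consequently
\[
E_{-j}:=\sum_{i\ne j}E_i=G_0+\sum_{i\ne j}G_i=\sum_{i\ne j}\tilde E_i .
\]
The linear forms that vanish on $E_{-j}$ are thus spanned by $(d\omega_j,d\zeta_j)$, and equally by $(d\tilde\omega_j,d\tilde\zeta_j)$. If $d\tilde\zeta_j$ is a multiple of $d\zeta_j$, then (\ref{eq:diff}) and the independence of $dq_j$ and $d\zeta_j$ give $\tilde\tau_j=\tau_j$. Suppose instead that $d\zeta_j$ and $d\tilde\zeta_j$ are independent. We derive a contradiction.

Both $\zeta_j$ and $\tilde\zeta_j$ are functions of $b_j$. Their differentials therefore span the same plane as $(dq_j,dv_j)$ at every point, and $b_j$ is constant along $E_{-j}$. The same follows for $u_j$, $\tilde u_j$, $\tau_j$, $\tilde\tau_j$, and $\psi_j$, so we may study these functions on the plane $E_j$. The right side of (\ref{eq:diff}) never vanishes, so $\tau_j\ne\tilde\tau_j$ everywhere.

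By (\ref{eq:dv}) and (\ref{eq:env}), the forms $\tau_j\,du_j$ and $d(v_j-\pi)$ agree on directions in $E_j$. Both vanish on $G_0\subset E_{-j}$, so they agree on $G_j$. Likewise, $\tilde\tau_j\,d\tilde u_j$ agrees with $d(v_j-\pi)$ on $\tilde E_j+G_0=G_j$. Hence, on the plane $E_j$,
\begin{equation}\label{eq:exact}
\tau_j\,du_j=\tilde\tau_j\,d\tilde u_j=d(v_j-\pi).
\end{equation}
The function $\Delta:=\tilde u_j-u_j=\tilde\omega_j-\omega_j$ is affine, and (\ref{eq:exact}) gives $(\tau_j-\tilde\tau_j)\,du_j=\tilde\tau_j\,d\Delta$. Since $u_j$ is not constant, $d\Delta\ne0$. So $du_j$ and $d\tilde u_j$ are nonzero multiples of $d\Delta$ at every point.

The form in (\ref{eq:exact}) is exact, so $d\tau_j\wedge du_j=0$ and $d\tilde\tau_j\wedge d\tilde u_j=0$. Thus $d\tau_j$ and $d\tilde\tau_j$ are also multiples of $d\Delta$. Choose a nonzero $e\in E_j$ with $d\Delta(e)=0$. Then $\tau_j=-\pi_{e_j}$ and $\tilde\tau_j=-\pi_{\tilde e_j}$ are constant along $e$. By symmetry of second derivatives, $\pi_e$ is constant along $e_j$ and along $\tilde e_j$. As a function of $b_j$, it is also constant along $E_{-j}$.

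These directions span $\R^N$. Indeed, $E_{-j}$ is the common kernel of $d\zeta_j$ and $d\tilde\zeta_j$. Since these two forms are not proportional, $e_j$ fixes $\zeta_j$ and moves $\tilde\zeta_j$, while $\tilde e_j$ fixes $\tilde\zeta_j$ and moves $\zeta_j$. So $\pi_e$ is constant. Lemma \ref{l:split}(a) gives $e\in G_0\cap E_j$, contrary to the definition of this case.
\end{proof}

\subsubsection{Step 3: Identification of Productivity and Technology}

When the wedges and quantities are known, (\ref{eq:dc}) reads
\begin{equation}\label{eq:solow}
\nabla c-\sum_j\tau_j\nabla q_j=\sum_j\tau_j\nabla\omega_j .
\end{equation}
The left side is a Solow (1957) residual, computed across states. The gradients on the right are constant, so they are the coefficients of an exact linear regression of that residual on $\tau$. The next proof shows that the regressors are never collinear.

\begin{prop}\label{p:tech}
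Under Assumptions \ref{a:reg}--\ref{a:dyn}, $\Delta_j:=\alpha_j\tilde u_j-u_j$ is constant for every $j$.
\end{prop}

\begin{proof}
Each $\Delta_j$ is affine. For $j\le n_0$, it equals $(\alpha_j-1)q_j+\alpha_j\tilde\omega_j-\omega_j$, and either $\alpha_j=1$ or $q_j$ is affine. For $j>n_0$, (\ref{eq:dv}) gives $\alpha_j\,d\tilde q_j=dq_j$, so $d\Delta_j=\alpha_j\,d\tilde\omega_j-d\omega_j$.

Comparing (\ref{eq:dc}) across the structures gives $\sum_j\tau_j\,d\Delta_j=0$. For any direction $e$, the constant vector $\sum_jd\Delta_j(e)\,e_j$ therefore lies in $G_0$. By Lemma \ref{l:split}(b), so does each of its terms. That is, $d\Delta_j(e)\,\tau_j\equiv0$, and so $d\Delta_j(e)=0$.
\end{proof}

\subsubsection{The Identified Set}

It remains to show that the factors $\alpha_j$ for $j\in\mathcal J$ cannot be removed.

\begin{prop}\label{p:sharp}
Under Assumptions \ref{a:reg}--\ref{a:dyn}, let $j\in\mathcal J$ and $\alpha>0$. There is an observationally equivalent structure with $\tilde\tau_j=\alpha\tau_j$ and $\tilde u_j=u_j/\alpha$, in which the other markets are unchanged.
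\end{prop}

\begin{proof}
Let $\tilde{\mathcal F}$ be the image of $\mathcal F$ when the $j$th coordinate is divided by $\alpha$. If $j>n_0$, set $\tilde V_j(q):=V_j(\alpha q)$ and $\tilde\omega_j:=\omega_j/\alpha$. If $j$ is log-linear, put $z:=q_j+\epsilon\zeta_j$ and set
\begin{equation}\label{eq:alt}
\tilde V_j(q,\zeta):=\bar V_j(\alpha(q+\epsilon\zeta)),\qquad
\tilde\zeta_j:=\frac{z/\alpha-q_j}{\epsilon},\qquad
\tilde\omega_j:=\frac{u_j}{\alpha}-q_j .
\end{equation}
Then $\tilde\omega_j-\epsilon\tilde\zeta_j=(\omega_j-\epsilon\zeta_j)/\alpha$. In both cases, any effective quantity $\hat u/\alpha$ yields the same cash flow in the new problem as $\hat u$ yields in the old one. The two maximization problems therefore correspond, and $\tilde u_j=u_j/\alpha$ is optimal. It gives the same $(w,c)$, with $\tilde\tau_j=\alpha\tau_j$.

The map $s\mapsto\tilde s$ is affine, by (L1) in the log-linear case. It is clearly invertible for $j>n_0$. In the log-linear case, the kernel of its linear part can contain only multiples of $e:=\epsilon e_j+f_j$. By (L2), $\pi_e=\psi_j-\epsilon\tau_j=0$, so $\tau_j=\bar V_j'(z)$ is constant along $e$. If $dz(e)\neq0$, then $z$ ranges over $\R$ along this direction. In that event $\bar V_j'$, and hence $\pi_{e_j}$, would be a nonzero constant, contradicting Lemma \ref{l:split}(a). So $dz(e)=0$ and $d\tilde\zeta_j(e)=1$, which proves invertibility.

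An invertible affine change of the state preserves Assumptions \ref{a:inv} and \ref{a:dyn}. Assumption \ref{a:reg} holds by construction.
\end{proof}

The construction leaves the other members of $\mathcal J$ in $\mathcal J$, so it can be applied to each in turn. Translating $\omega$ and $\mathcal F$ together also changes nothing observable. With Propositions \ref{p:wedge} and \ref{p:tech}, this proves the main result.

\begin{thm}\label{t:main}
Under Assumptions \ref{a:reg}--\ref{a:dyn}, the identified set for the wedges and effective quantities, as functions of $w$, consists exactly of
\[
\tilde\mu_j=\alpha_j\mu_j,\qquad \tilde u_j=u_j/\alpha_j+\beta_j\qquad(j=1,\dots,n),
\]
where $\beta_j\in\R$ is arbitrary, $\alpha_j>0$ is arbitrary for $j\in\mathcal J$, and $\alpha_j=1$ for $j\notin\mathcal J$. In particular, in a market with quantity data, the markup or markdown is point identified if and only if the market is not log-linear.
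\end{thm}

\begin{cor}
Suppose that Assumptions \ref{a:reg}--\ref{a:dyn} hold.

(a) If $\mathcal J$ is empty, all markups and markdowns are identified. The productivities $\omega$, and the part of $\mathcal F$ that firms use, are identified up to location. Output elasticities of the flexible inputs and their elasticities of substitution are identified on any open piece of a smooth frontier that firms use.

(b) Suppose that the firm has one output, that its quantity is unobserved, and that $\mathcal J$ contains no other market. Then markdowns, input-augmenting productivities, and elasticities of substitution are identified as in (a), and the markup is identified up to scale.
\end{cor}

\begin{proof}
For $j\notin\mathcal J$, we have $\omega_j=u_j-q_j$ with $q_j$ observed. Elasticities are unaffected by translating log quantities. In (b), rescaling the output coordinate relabels the isoquants without changing them.
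\end{proof}

\begin{rem}
Log-linearity can be checked from the population distribution. Case 2 above and the proof of Proposition \ref{p:sharp} show that a market $j\le n_0$ is log-linear exactly when $q_j$ is affine in the identified state and $\dim G_j=\dim G_0+1$. Requiring markups and markdowns to be at least one would restrict $\alpha_j$ to an interval, but would not restore point identification.
\end{rem}

\begin{rem}\label{r:markov}
The Markov property alone is not enough. Apply (\ref{eq:alt}) to the labor market of subsection \ref{sub:example}, with any admissible $\rho$ and with $\epsilon=1/\delta$. In the coordinates $(\omega^H,\zeta_1,a_2,\zeta_2)$, the change of state divides $a_2$ by $\alpha$ and adds $(1/\alpha-1)\ln W$ to $\zeta_2$. Since $W$ depends only on the first three coordinates, this change is a diffeomorphism. The new state is Markov whenever the old one is. It generates the same data with markdown $\alpha\delta$.
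\end{rem}

\subsubsection{Comparison to Earlier Approaches}

First, Kasahara and Sugita (2020) have one Hicks-neutral shock and a flexible input bought competitively. At given capital and labor, their setting corresponds to $n=1$ and $n_0=0$, where Theorem \ref{t:main} returns their identification up to scale. Chow, Kasahara, and Sugita (2026) add a demand shock, which is either transitory or handled with an instrument. Neither paper has markdowns or biased technology. Duffy and Mavroeidis (2026) leave the linear transformation of the shocks to be fixed by outside restrictions, as in a linear vector autoregression. Propositions \ref{p:wedge} and \ref{p:tech} show that profit maximization supplies the restrictions needed here.

Second, work on non-neutral productivity has needed more structure on markets or technology. Demirer (2020) allows a nonparametric technology but takes input markets to be competitive. Malikov, Zhao, and Zhang (2023) dispense with price variation, but keep competitive factor markets and obtain only partial identification once firms have output market power. Ackerberg, Hahn, and Pan (2022) use the timing of input choices to handle a nonseparable productivity shock. Rubens, Wu, and Xu (2026) allow both monopsony and bias within a specified model of labor supply and production. Theorem \ref{t:main} needs no competitive input, no predetermined input, no excluded variable, and no parametric form. The assumptions are not nested, however, since we require additive independent innovations for the entire state.

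Third, the role of log-linearity recalls Ekeland, Heckman, and Nesheim (2004), who show that the familiar non-identification of hedonic models is an artifact of a linear special case. Theorem \ref{t:main} gives a counterpart for production data and describes the special case exactly.

\subsection{Fixing Normalization across Capital Levels}\label{sub:capital}

So far the location of $\omega$ may differ across values of $k_t$. This does not affect wedges or substitution among flexible inputs, but it does affect the measured contribution of capital. Let $k_t$ now denote capital. If capital varies given the predictors of productivity, as in Kasahara and Sugita (2020), the locations can be aligned.

\begin{prop}
Suppose that Assumptions \ref{a:reg}--\ref{a:dyn} hold, with $\mathcal J$ empty, at every value of $k_t$. Suppose that in both structures $E[\omega_t\mid x_t,k_t]$ exists and does not depend on $k_t$, and that the law of $(x_t,k_t)$ has the same null sets as the product of its marginals. Then $\tilde\omega_t-\omega_t$ is almost surely constant. The dependence of the frontier on capital is therefore identified.
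\end{prop}

\begin{proof}
By Theorem \ref{t:main}, $\tilde\omega_t-\omega_t=\beta(k_t)$ for some function $\beta$. Taking conditional expectations shows that $\beta(k_t)$ almost surely equals a function of $x_t$. The equality also holds under the product measure, where its two sides are independent. Both sides are therefore constant.
\end{proof}

\subsection{Identification in Alternative Settings}\label{sub:alt}

\subsubsection{Other Configurations of Shocks}

Some goods may have no augmenting shock, some prices may not vary, and competitive prices may be determined in general equilibrium. The following assumption replaces Assumptions \ref{a:reg} and \ref{a:inv}.

\begin{assumption}\label{a:gen}
The state $s\in\R^N$ has any dimension, and $\omega$ and $\zeta$ are unknown affine functions of it. The observed vector $w$ includes $(q,v,c)$ and is a $C^2$ diffeomorphism from $\R^N$ onto a manifold $\mathcal W$. The firm maximizes profit over $\mathcal F$. Each market satisfies one of two conditions:

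(a) It is known to be competitive, so that $\tau_j=v_j$. Its price may be any function of $s$.

(b) $v_j=V_j(q_j,\zeta_j)$ with $V_j$ of class $C^1$, and on no nonempty open set do the gradients $\nabla q_j(s)$ lie in a fixed subspace of dimension at most two.
\end{assumption}

Let $\mathcal N:=\{a\in\R^n:a'\tau(s)=0\text{ for all }s\}$. This is the set of directions that are tangent to the frontier wherever firms operate, such as proportional expansion under constant returns.

\begin{prop}\label{p:gen}
Under Assumptions \ref{a:dyn} and \ref{a:gen}, $\tau$ is identified, and $\tilde\omega-\omega$ takes values in a translate of $\mathcal N$.
\end{prop}

\begin{proof}
The proof of Proposition \ref{p:state} and the derivation of (\ref{eq:dc}) are unchanged. In a market of type (b), (\ref{eq:diff}) holds. On the open set where $\tilde\tau_j\ne\tau_j$, it places $dq_j$ in the fixed span of $d\zeta_j$ and $d\tilde\zeta_j$, so that set is empty. Then (\ref{eq:solow}) gives $\sum_j\tau_j\,d(\tilde\omega_j-\omega_j)=0$. The constant differential of $\tilde\omega-\omega$ therefore maps into $\mathcal N$.
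\end{proof}

\subsubsection{The Diamond--McFadden--Rodriguez Problem}

Let $Y=F(e^{\omega^K}K,e^{\omega^L}L)$, where $F$ is an unknown $C^2$ function with constant returns to scale. Factors are paid their marginal products, and $S$ denotes the labor share. Factor quantities and prices may respond to current technology in any way consistent with Assumption \ref{a:gen}.

\begin{cor}
Suppose that Assumptions \ref{a:dyn} and \ref{a:gen} hold with all markets competitive, and that $S$ is not constant. Then $\omega^K$ and $\omega^L$ are identified up to location. The elasticity of substitution is identified on the interior of the range of effective capital--labor ratios.
\end{cor}

\begin{proof}
Here $c=0$ and $\omega=(0,\omega^K,\omega^L)$, and $\tau$ is proportional to $(1,\,S-1,\,-S)$. Since $S$ takes at least two values, $\mathcal N$ is spanned by $(1,1,1)$. The first component of $\tilde\omega-\omega$ is zero, so by Proposition \ref{p:gen} the others are constant. Effective inputs are then known up to their units, and so is $F$ on their range. The range of their ratio is a nondegenerate interval, because $S$ is a nonconstant function of that ratio.
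\end{proof}

For example, let $F$ be CES with elasticity other than one. Let $s=(\omega^K,\omega^L,\ln K,\ln L)$ follow a Gaussian vector autoregression with a nonsingular coefficient matrix and any positive definite innovation covariance. The share reveals the effective ratio and output reveals the effective levels, so the assumptions hold. The econometrician need not know that $F$ is CES or that the dynamics are linear or Gaussian.

\subsubsection{Unknown Conduct}

A firm may internalize only part of its effect on prices. Its perceived marginal cash flow then differs from the slope of $V_j$, and (\ref{eq:env}) fails. Identification remains possible if the perceived margin is not a function of a single linear index.

\begin{assumption}\label{a:conduct}
All quantities are observed. In place of (\ref{eq:max}), choices satisfy $c=C(u)$ and $\partial C(u)/\partial u_j=\tau_j:=T_j(q_j,\zeta_j)$. Here $T_j$ is an unknown $C^1$ function, and $\nabla C$ is a $C^1$ diffeomorphism between open sets. For each $j$: (a) $\partial c/\partial b_j\neq0$ on a dense subset of $\mathcal W$; (b) the partial derivatives $T_{jq}$ and $T_{j\zeta}$ are linearly independent as functions on $\mathcal W$.
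\end{assumption}

\begin{prop}
Under Assumptions \ref{a:reg}(a), \ref{a:inv}, \ref{a:dyn}, and \ref{a:conduct}, $\tau$ is identified and $\omega$ is identified up to location.
\end{prop}

\begin{proof}
Inverting $\nabla C$ and $\nabla\tilde C$ gives $c=\Gamma(\tau)=\tilde\Gamma(\tilde\tau)$ for $C^1$ functions $\Gamma$ and $\tilde\Gamma$. Since $\tau_i$ and $\tilde\tau_i$ depend only on $b_i$,
\[
\frac{\partial c}{\partial b_j}=\frac{\partial\Gamma}{\partial\tau_j}\frac{\partial\tau_j}{\partial b_j}=\frac{\partial\tilde\Gamma}{\partial\tilde\tau_j}\frac{\partial\tilde\tau_j}{\partial b_j}.
\]
Use $(q,\zeta)$ as coordinates, and consider the vector field $Z_j:=T_{j\zeta}\,\partial/\partial q_j-T_{jq}\,\partial/\partial\zeta_j$. It annihilates $\tau$. By the display, (a), and continuity, it also annihilates $\tilde\tau$. Hence it annihilates $u$, $\tilde u$, and the function $\Delta:=\tilde u-u=\tilde\omega-\omega$, which is affine by Proposition \ref{p:state}.

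Along $Z_j$ we have $d\omega=-dq$, so the state moves in the direction $-T_{j\zeta}e_j-T_{jq}f_j$. Therefore $T_{j\zeta}\,d\Delta(e_j)+T_{jq}\,d\Delta(f_j)=0$, and (b) gives $d\Delta(e_j)=d\Delta(f_j)=0$. As $j$ is arbitrary, $\Delta$ is constant.

Finally, $\sum_j\tau_j\,du_j=dc=\sum_j\tilde\tau_j\,du_j$. By (a), $d\tau$ and hence $du$ have rank $n$ on a dense set. So $\tilde\tau=\tau$.
\end{proof}

\section{Concluding Remarks}\label{sec:concl}

Market power and biased technology leave the same trace in a single cost share, but different traces in the dynamics of a firm's accounts. When the shocks are invertible and have additive independent innovations, these dynamics and profit maximization identify markups, markdowns, augmenting productivities, and elasticities of substitution. With quantity data, exact log-linearity is the only obstacle.

The restriction on innovations has real content, as Remark \ref{r:markov} shows, and we have assumed that the data are measured without error. Our results concern identification only. Because the information comes from curvature, estimates may be imprecise near the log-linear case. Inference that remains valid there is a natural next problem.

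\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

Ackerberg, D., Hahn, J., and Pan, Q. (2022), ``Nonparametric Identification Using Timing and Information Set Assumptions with an Application to Non-Hicks Neutral Productivity Shocks,'' working paper.

Berry, S. and Haile, P. (2018), ``Identification of Nonparametric Simultaneous Equations Models with a Residual Index Structure,'' \emph{Econometrica}, 86, 289--315.

Cairncross, J., Morrow, P., Orr, S., and Rachapalli, S. (2023), ``Multi-Product Markups,'' working paper.

Chiappori, P.-A., Komunjer, I., and Kristensen, D. (2015), ``Nonparametric Identification and Estimation of Transformation Models,'' \emph{Journal of Econometrics}, 188, 22--39.

Chow, C.~P., Kasahara, H., and Sugita, Y. (2026), ``Identification and Estimation of Production Function and Consumer Demand Function under Monopolistic Competition from Revenue Data,'' arXiv:2603.01492.

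De Loecker, J. and Warzynski, F. (2012), ``Markups and Firm-Level Export Status,'' \emph{American Economic Review}, 102, 2437--2471.

Demirer, M. (2020), ``Production Function Estimation with Factor-Augmenting Technology: An Application to Markups,'' working paper.

Diamond, P., McFadden, D., and Rodriguez, M. (1978), ``Measurement of the Elasticity of Factor Substitution and Bias of Technical Change,'' in \emph{Production Economics: A Dual Approach to Theory and Applications}, vol.~2, eds. Fuss, M. and McFadden, D., North-Holland.

Dobbelaere, S. and Mairesse, J. (2013), ``Panel Data Estimates of the Production Function and Product and Labor Market Imperfections,'' \emph{Journal of Applied Econometrics}, 28, 1--46.

Doraszelski, U. and Jaumandreu, J. (2018), ``Measuring the Bias of Technological Change,'' \emph{Journal of Political Economy}, 126, 1027--1084.

Duffy, J.~A. and Mavroeidis, S. (2026), ``Identification in (Endogenously) Nonlinear SVARs Is Easier Than You Think,'' arXiv:2604.07718.

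Ekeland, I., Heckman, J.~J., and Nesheim, L. (2004), ``Identification and Estimation of Hedonic Models,'' \emph{Journal of Political Economy}, 112, S60--S109.

Fernald, J., Gandhi, A., Ruzic, D., and Traina, J. (2026), ``Micro and Macro Perspectives on Production-Based Markups,'' arXiv:2604.13224.

Hall, R.~E. (1988), ``The Relation between Price and Marginal Cost in U.S. Industry,'' \emph{Journal of Political Economy}, 96, 921--947.

Kasahara, H. and Sugita, Y. (2020), ``Nonparametric Identification of Production Function, Total Factor Productivity, and Markup from Revenue Data,'' arXiv preprint.

Le\'on-Ledesma, M., McAdam, P., and Willman, A. (2010), ``Identifying the Elasticity of Substitution with Biased Technical Change,'' \emph{American Economic Review}, 100, 1330--1357.

Malikov, E., Zhao, S., and Zhang, J. (2023), ``A System Approach to Structural Identification of Production Functions with Multi-Dimensional Productivity,'' arXiv:2302.13429.

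Matzkin, R.~L. (2008), ``Identification in Nonparametric Simultaneous Equations Models,'' \emph{Econometrica}, 76, 945--978.

Olley, G.~S. and Pakes, A. (1996), ``The Dynamics of Productivity in the Telecommunications Equipment Industry,'' \emph{Econometrica}, 64, 1263--1297.

Raval, D. (2019), ``The Micro Elasticity of Substitution and Non-Neutral Technology,'' \emph{RAND Journal of Economics}, 50, 147--167.

Raval, D. (2023), ``Testing the Production Approach to Markup Estimation,'' \emph{Review of Economic Studies}, 90, 2592--2611.

Rubens, M., Wu, Y., and Xu, M. (2026), ``Exploiting or Augmenting Labor?'' \emph{American Economic Review: Insights}, 8, 72--89.

Solow, R.~M. (1957), ``Technical Change and the Aggregate Production Function,'' \emph{Review of Economics and Statistics}, 39, 312--320.

Yeh, C., Macaluso, C., and Hershbein, B. (2022), ``Monopsony in the US Labor Market,'' \emph{American Economic Review}, 112, 2099--2138.
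\par}

\end{document}
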